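\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in,top=1.2in,bottom=1.2in]{geometry}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*),leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Om}{\Omega}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\Barc}{\mathrm{Bar}}
\newcommand{\Cobar}{\mathrm{Cobar}}
\newcommand{\real}[1]{\langle #1\rangle}

\title{The Bangert--Hingston theorem for Reeb flows}
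\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension at least two whose fundamental group is infinite and abelian or, more generally, infinite and virtually solvable or linear. We show that every Reeb flow on the cosphere bundle of $M$ has at least $cT^{2}/\log T$ simple closed orbits of period at most $T$. This extends the theorem of Bangert and Hingston to arbitrary contact forms, and improves their rate $T/\log T$ even for Riemannian metrics. The proof combines the Viterbo isomorphism with a Hurewicz argument for a local system of linear recurrent sequences, followed by reduction modulo a large prime.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $M$ be a closed connected manifold of dimension $n\ge 2$, and let $\alpha$ be a contact form defining the standard co-oriented contact structure on the cosphere bundle $S^{*}M$. A closed orbit of the Reeb flow of $\alpha$ is \emph{simple} if it is not an iterate of a shorter one. Write $N_{\alpha}(T)\in \{0,1,\dots,\infty\}$ for the number of simple closed orbits of period at most $T$. If $\alpha$ comes from a Riemannian or Finsler metric, then $N_{\alpha}(T)$ counts the oriented prime closed geodesics of length at most $T$. A basic problem is to find lower bounds for $N_{\alpha}$ which hold for every $\alpha$, with no genericity assumption.

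If $\pi_{1}(M)$ has many conjugacy classes which are not powers, it is enough to find one orbit in each of them. The first difficult case is $\pi_{1}(M)=\Z$, where all but two free homotopy classes are proper powers. In 1984, Bangert and Hingston \cite{BH84} settled this case for Riemannian metrics: if $\pi_{1}(M)$ is infinite abelian, the number of closed geodesics grows at least like $T/\log T$. Other fundamental groups were treated by Ballmann \cite{Bal86} and Taimanov \cite{Tai85}; see \cite{SZ23,CM25} for recent results, largely about generic metrics. This leaves two questions. Does the theorem hold for all Reeb flows? And can the rate be improved? Partial answers to the first question were given by Pellegrini \cite{Pel23} and by Fernandes and Pering \cite{FP26}. As for the second, to our knowledge $T/\log T$ has remained the best bound valid for every Riemannian metric when $\pi_{1}(M)=\Z$.

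We answer both questions affirmatively.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension at least two. Suppose that $\pi_{1}(M)$ is infinite, and is either virtually solvable or linear over a field. Then every contact form $\alpha$ on $S^{*}M$ satisfies
\[
\liminf_{T\to\infty}\frac{N_{\alpha}(T)\log T}{T^{2}}>0\qquad\text{and}\qquad \limsup_{T\to\infty}\frac{N_{\alpha}(T)}{T^{2}}>0.
\]
\end{theorem}

The contact form may be degenerate, and no convexity is assumed. The substance of the theorem is the case $\pi_{1}(M)=\Z$; groups which are not virtually cyclic are handled by counting conjugacy classes. For abelian groups of rank $r\ge 2$ that count gives $T^{r}$, and our method again gains a factor of $T$.

\begin{theorem}\label{thm:rank}
Let $M$ be a closed manifold whose fundamental group has a finite index subgroup isomorphic to $\Z^{r}$, $r\ge 2$. Suppose that the reduced rational homology of the universal cover is non-zero and finite dimensional. Then $\liminf_{T\to\infty}N_{\alpha}(T)/T^{r+1}>0$ for every contact form $\alpha$ on $S^{*}M$.
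\end{theorem}

This applies, for instance, to every bundle over the torus $T^{r}$ whose fiber is a simply connected closed manifold of positive dimension.

The orbits we find are told apart by two invariants only: the free homotopy class $[\gamma]$ of their projection to $M$, and the mean index $\widehat\mu(\gamma)\in\R$. Let $P_{\alpha}(T)\le N_{\alpha}(T)$ be the number of distinct pairs $([\gamma],\widehat\mu(\gamma))$, where $\gamma$ ranges over the simple closed orbits of period at most $T$. \emph{We prove both theorems with $P_{\alpha}$ in place of $N_{\alpha}$.} In this form the exponents $2$ and $r+1$ are optimal. Indeed, on the product of a flat torus $T^{r}$ and a round sphere $S^{k}$, $k\ge 2$, the pair attached to a closed geodesic is determined by its class in $\Z^{r}$ and the number of turns it makes on the sphere, so $P_{\alpha}(T)=O(T^{r+1})$. We do not know whether the logarithm can be removed from the first inequality of Theorem \ref{thm:main}, or whether the theorem holds for every infinite fundamental group.

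Our argument starts from an idea of Bro\'ci\'c, Cant, and Shelukhin \cite{BCS24}. In their proof of the chord conjecture for conormal bundles, the first non-trivial relative homotopy group of a path space is converted, by the Hurewicz theorem, into homology with coefficients in the group ring, which Floer theory can detect. This produces one non-zero class. To count orbits we need a two-parameter family of classes, with control on their degrees and lengths. We obtain it by replacing the group ring with a local system of \emph{commutative algebras} which still sees the homology of the universal cover, and whose elements become periodic modulo almost every prime. The outcome is the following statement. Here $L_{g}M$ is the component of the free loop space indexed by $g$, and $L^{\le a}_{g}M$ is the subset of loops $c:\R/\Z\to M$ with $\int|c'|^{2}\le a^{2}$.

\begin{theorem}\label{thm:loops}
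Let $M$ be a closed Riemannian manifold with $\pi_{1}(M)\cong\Z^{r}$, $r\ge 1$, whose universal cover $X$ has non-zero reduced rational homology. If $r\ge 2$, assume that $H_{*}(X;\Q)$ is finite dimensional. For every sufficiently large prime $p$ there are a finite cover $M'\to M$, integers $q_{0}\ge 0$ and $q_{1}\ge 2$, and a constant $C$, such that the map
\[
H_{q_{0}+jq_{1}}\big(L_{g}^{\le C(1+|g|+j)}M';\F_{p}\big)\to H_{q_{0}+jq_{1}}(L_{g}M';\F_{p})
\]
is non-zero for all $g\in\pi_{1}(M')$ and all $j\ge 0$. Here $|g|$ denotes word length.
\end{theorem}

Rational coefficients would not work. If $M$ is the mapping torus of a diffeomorphism of $S^{3}\times S^{3}$ acting on $\pi_{3}$ by a hyperbolic matrix $A$, then $A^{m}-1$ is invertible over $\Q$ for $m\ne 0$, and every component of non-contractible loops has the rational homology of a circle.

Here is a sketch of the proof for $\pi_{1}(M)=\Z$ and $M$ orientable. Note that $X$ is then not rationally acyclic, since $H_{n}(M;\Q)\ne 0$.

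First, we use the local system $\cO$ of two-sided linear recurrent sequences of rational numbers. The cohomology $H^{*}(M;\cO)$ is the part of $H^{*}(X;\Q)$ on which the deck group acts locally finitely. We compare $X$ with a product of Eilenberg--MacLane spaces in even degrees, and apply the relative Hurewicz theorem in the first degree where the comparison breaks down. This gives $\cO$-valued forms $x_{1},\dots,x_{s}$ of even degree and $y$ of odd degree, with $dx_{i}=0$ and $dy=f(x_{1},\dots,x_{s})$, all of which are detected by homotopy classes of spheres.

Second, we pass from forms to simplicial cochains. The resulting structure is encoded by finitely many recurrent sequences. Modulo a large prime these are periodic, so the structure descends to a finite cover $M'$. It detects Pontryagin products $wz^{j}g$ in the homology of the free loop space of $M'$, where $w$ and $z$ are two fixed classes of based loops. This proves Theorem \ref{thm:loops}.

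Finally, the Viterbo isomorphism turns these classes into closed Reeb orbits. In the class $m\in\Z$ we find a number of different mean indices proportional to $m$, realized by orbits of period $O(m)$. If $m$ is prime, such an orbit is either simple or the $m$-th iterate of an orbit of bounded period. Hence all but boundedly many are simple, and summing over the primes gives $T^{2}/\log T$.

Let us compare this with earlier work. The proof in \cite{BH84} rests on minimization and minimax arguments for the energy, which have no direct counterpart for general Reeb flows. The use of prime classes to exclude iterates is taken from there, and the use of the mean index to separate orbits goes back to Gromoll and Meyer \cite{GM69}. Their theorem was extended to Reeb flows by McLean \cite{McL12} and by Hryniewicz and Macarini \cite{HM15}; these results give infinitely many orbits under homological hypotheses, but no rate. Pellegrini \cite{Pel23} obtained logarithmic growth for non-degenerate forms, on manifolds with a circle action and non-zero first Betti number. Fernandes and Pering \cite{FP26} study the growth of Reeb orbits by means of non-nilpotent classes for the Chas--Sullivan product. We need neither hypothesis. For reversible Finsler metrics on $S^{2}$, the growth exponent two was obtained by Albach \cite{Alb25} using low-dimensional methods.

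On the topological side, the cocycles in \S\ref{sec:tate} are divided power versions of those used by Sullivan and Vigu\'e-Poirrier for simply connected spaces over $\Q$; see \cite{VS76}. Cochains with values in representative functions on the fundamental group are familiar from the work of Hain \cite{Hai98} and of Katzarkov, Pantev, and To\"en \cite{KPT08}.

Combined with a theorem of Barnea, Camina, Ershov, and Lewis \cite{BCEL}, our result also gives a qualitative statement for a larger class of groups.

\begin{theorem}\label{thm:resfin}
If $M$ is a closed manifold of dimension at least two with infinite residually finite fundamental group, then every contact form on $S^{*}M$ has infinitely many simple closed Reeb orbits.
\end{theorem}

\subsection{The locally finite local system}
\label{sec:local-system}

Let $\pi=\Z^{r}$. For a $\Q[\pi]$-module $E$, let $E_{\fin}\subset E$ be the submodule of \emph{locally finite} elements, meaning those whose orbit spans a finite dimensional vector space. If $E$ is a differential graded algebra (dga) on which $\pi$ acts by automorphisms, then $E_{\fin}$ is a sub-dga. Define
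\[
\cO:=(\Q^{\pi})_{\fin},
\]
where $\Q^{\pi}$ is the algebra of all functions $\pi\to\Q$, with the action by translations. For $r=1$ this is the algebra of sequences satisfying a linear recurrence with constant coefficients.

If $X$ is the universal cover of a finite simplicial complex $M$ with fundamental group $\pi$, then $C^{*}(X;\Q)_{\fin}$ is the simplicial cochain algebra of $M$ with coefficients in the local system $\cO$. We will work on $X$.

\subsection{Structure of the paper}

Cohomology with coefficients in $\cO$ is computed in \S\ref{sec:fin}, and the Hurewicz argument is given in \S\ref{sec:hurewicz}. Theorem \ref{thm:loops} is proved in \S\ref{sec:modp}. In \S\ref{sec:floer} we pass from homology classes to Reeb orbits, and in \S\ref{sec:count} we count the orbits. Appendix \ref{sec:appendix} contains the homological algebra used to detect classes in the free loop space.

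\section{Proofs}
\label{sec:proofs}

Until the end of \S\ref{sec:modp}, $M$ and $X$ are as in Theorem \ref{thm:loops} and $\pi=\pi_{1}(M)$. We fix a triangulation of $M$ with ordered vertices and lift it to $X$, so that $\pi$ acts freely on the simplicial set $X$. Since $\Q[\pi]$ is noetherian, each $H_{k}(X;\Q)$ is a finitely generated $\Q[\pi]$-module.

\subsection{Cohomology with locally finite coefficients}
\label{sec:fin}

\begin{lemma}\label{lem:fin}
The following statements hold.
\begin{enumerate}
\item If $E$ is an injective $\Q[\pi]$-module, then so is $E_{\fin}$.
\item If $H$ is a finitely generated $\Q[\pi]$-module, then $\Hom_{\Q[\pi]}(H,\cO)=\Hom_{\Q}(H,\Q)_{\fin}$, and this is non-zero when $H\ne 0$.
\item For each $a\in\cO$ there is an integer $D\ge 1$ such that $a$ takes values in $\Z[1/D]$ and, for every prime $p\nmid D$, the reduction of $a$ modulo $p$ is invariant under a finite index subgroup of $\pi$.
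\end{enumerate}
\end{lemma}

\begin{proof}
By the Nullstellensatz, $\Q[\pi]/\mathfrak{m}$ is finite dimensional for every maximal ideal $\mathfrak{m}$. Hence $E_{\fin}=\bigoplus_{\mathfrak{m}}\Gamma_{\mathfrak{m}}(E)$, where $\Gamma_{\mathfrak{m}}(E)$ consists of the elements killed by a power of $\mathfrak{m}$. Over a noetherian ring, $\Gamma_{\mathfrak{m}}$ preserves injective modules \cite[Lemma III.3.2]{Har77}, and so do direct sums. This proves (i).

We have $\Hom_{\Q[\pi]}(H,\Q^{\pi})=\Hom_{\Q}(H,\Q)$. Since $H$ is finitely generated, a homomorphism $H\to\Q^{\pi}$ lands in $\cO$ exactly when its image is finite dimensional, that is, when the corresponding functional is locally finite. If $H\ne 0$ it has a simple quotient, which is finite dimensional. This proves (ii).

For (iii), write $a(g)=\ell(\rho(g)v)$ for a representation $\rho:\pi\to \mathrm{GL}_{d}(\Q)$, a vector $v$, and a covector $\ell$. Choose $D$ so that $v$, $\ell$, and the images of a basis of $\pi$ and of their inverses have entries in $\Z[1/D]$. Modulo $p\nmid D$, the kernel of $\rho$ has finite index.
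\end{proof}

Let $A^{*}(X)$ be Sullivan's commutative dga of rational polynomial forms, and let $C^{*}(X)$ be the dga of normalized rational cochains. By \cite[Theorem 10.9]{FHT01} there are quasi-isomorphisms of dgas
\begin{equation}\label{eq:zigzag}
C^{*}(X)\longrightarrow D^{*}(X)\longleftarrow A^{*}(X),
\end{equation}
natural in the simplicial set, where $D^{*}$ is the functor denoted there by $C_{PL}\otimes A_{PL}$.

\begin{lemma}\label{lem:derham}
The maps in \eqref{eq:zigzag} restrict to quasi-isomorphisms between the subalgebras of locally finite elements. The cohomology of each of these subalgebras maps isomorphically onto $H^{*}(X;\Q)_{\fin}$.
\end{lemma}

\begin{proof}
For each of the three functors, restriction to a subcomplex is surjective \cite[\S10]{FHT01}. The kernel of the restriction from the $i$-skeleton to the $(i-1)$-skeleton is a product of copies of one vector space, indexed by the non-degenerate $i$-simplices. As $\pi$ permutes these freely, the kernel has the form $\Hom_{\Q}(\Q[\pi],V)$, which is an injective module. Thus the three dgas are bounded below complexes of injective $\Q[\pi]$-modules. Quasi-isomorphisms between such complexes are $\Q[\pi]$-linear homotopy equivalences, so they remain quasi-isomorphisms after applying $E\mapsto E_{\fin}$.

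By Lemma \ref{lem:fin}(ii), $C^{*}(X)_{\fin}=\Hom_{\Q[\pi]}(C_{*}(X),\cO)$. Since $\cO$ is injective, its cohomology is $\Hom_{\Q[\pi]}(H_{*}(X;\Q),\cO)=H^{*}(X;\Q)_{\fin}$.
\end{proof}

We will use this as follows: a locally finite class is represented by a locally finite form, and a locally finite form which is exact has a locally finite primitive.

\subsection{Test algebras and the Hurewicz theorem}
\label{sec:hurewicz}

\subsubsection{Test algebras}

A \emph{test algebra} over a commutative ring $S$ is a dga of the form
\[
B=S[x_{1},\dots,x_{s}]\otimes\Lambda(y),\qquad dx_{i}=0,\qquad dy=f(x_{1},\dots,x_{s}).
\]
Here $s\ge 0$, the $x_{i}$ have even degrees $\ge 2$, the exterior generator $y$ has odd degree $\ge 3$, and the polynomial $f$ has no constant or linear terms. We allow $f=0$.

Over $\Q$, a test algebra is a minimal Sullivan algebra. Recall from \cite[\S17]{FHT01} that a simply connected minimal Sullivan algebra $B$ of finite type has a spatial realization $\real{B}$. This is a simply connected rational space with model $B$, whose homotopy groups are dual to the generators of $B$. A dga map $B\to A^{*}(X)$ is adjoint to a map $X\to\real{B}$.

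\begin{prop}\label{prop:hurewicz}
There are a test algebra $B$ over $\Q$ and a dga map $\varphi:B\to A^{*}(X)_{\fin}$ whose adjoint $X\to\real{B}$ is surjective on rational homotopy groups.
\end{prop}

The rest of \S\ref{sec:hurewicz} is the proof. Abbreviate $H^{k}=H^{k}(X;\Q)$.

\subsubsection{The first degree in which the cohomology is not polynomial}

Consider pairs $(P,k)$, where $k\ge 2$ and $P$ is a polynomial algebra over $\Q$ on finitely many generators of positive even degrees $<k$, equipped with an algebra map $P\to H^{*}$. Call the pair \emph{admissible} if this map is bijective in degrees $<k$ and injective in degree $k$. The pair $(\Q,2)$ is admissible, because $X$ is simply connected.

Let $(P,k)$ be admissible. If $k$ is even and $H^{k}$ is finite dimensional, adjoin to $P$ a basis of a complement of $P^{k}$ in $H^{k}$. This gives an admissible pair $(P',k+1)$, since $P'$ vanishes in odd degrees. If $k$ is odd, $H^{k}=0$, and $P^{k+1}\to H^{k+1}$ is injective, then $(P,k+1)$ is admissible.

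These steps cannot continue forever. Otherwise $H^{*}$ would be a polynomial algebra vanishing above degree $n$, so $X$ would be rationally acyclic. We therefore reach an admissible pair $(P,k)$ for which one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $k$ is odd, and either $H^{k}\ne 0$ or $P^{k+1}\to H^{k+1}$ is not injective;
\item $k$ is even and $H^{k}$ is infinite dimensional.
\end{enumerate}

The generators of $P$ map to finite dimensional groups $H^{i}$, so their images are locally finite. Choosing representatives gives a dga map $P\to A^{*}(X)_{\fin}$, and hence a map from $X$ to $K=\real{P}$, which we treat as an inclusion. Admissibility says that $H^{i}(K,X;\Q)=0$ for $i\le k$. Apply the relative Hurewicz theorem to the pair $(K,X_{\Q})$ of simply connected rational spaces. It shows that $\pi_{i}(X)\otimes\Q\to\pi_{i}(K)$ is bijective for $i<k$ and, since $\pi_{k}(K)=\pi_{k+1}(K)=0$, that there is a natural isomorphism
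\begin{equation}\label{eq:hurewicz}
H^{k+1}(K,X;\Q)\cong\Hom(\pi_{k+1}(K,X_{\Q}),\Q)\cong\Hom(\pi_{k}(X),\Q).
\end{equation}
No finiteness assumption on $H^{k}$ is needed here. Under \eqref{eq:hurewicz}, the coboundary $H^{k}\to H^{k+1}(K,X;\Q)$ is evaluation on spheres. Consequently,
\begin{equation}\label{eq:spherical}
\text{a class in $H^{k}$ vanishes on $\pi_{k}(X)$ if and only if it lies in $P^{k}$.}
\end{equation}

\subsubsection{Case (a)}

If $H^{k}\ne 0$, set $f=0$ and let $a$ be a locally finite closed $k$-form with $[a]\ne 0$. Such a form exists by Lemmas \ref{lem:fin}(ii) and \ref{lem:derham}. If $H^{k}=0$, let $f\ne 0$ lie in the kernel of $P^{k+1}\to H^{k+1}$, and let $a$ be a locally finite primitive of the image of $f$. The polynomial $f$ has no linear term, for degree reasons. Put $B=P\otimes\Lambda(y)$ with $dy=f$, and extend $P\to A^{*}(X)_{\fin}$ by $\varphi(y)=a$.

The map $X\to K$ now factors through $\real{B}$. The homotopy groups of $\real{B}$ are those of $K$, together with a copy of $\Q$ in degree $k$. So we only need to check that $\pi_{k}(X)\to\pi_{k}\real{B}$ is non-zero.

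Compute relative cohomology using mapping cones of the algebras of forms. The pair $(f,y)$ defines a class in $H^{k+1}(K,\real{B};\Q)$, which pulls back to the class of $(f,a)$ in $H^{k+1}(K,X;\Q)$. The latter is non-zero. Indeed, if $f\ne 0$ it maps to $f\in H^{k+1}(K;\Q)$; if $f=0$ it is the coboundary of $[a]\ne 0$, and $H^{k}(K;\Q)=0$. The isomorphism \eqref{eq:hurewicz} also holds with $\real{B}$ in place of $X$, and its naturality shows that $\pi_{k}(X)\to\pi_{k}\real{B}$ is non-zero.

\subsubsection{Case (b)}

By hypothesis this case occurs only for $r=1$, so $\Q[\pi]=\Q[t^{\pm1}]$ is a principal ideal domain. The finitely generated module $H_{k}(X;\Q)$ is infinite dimensional, so it has a free summand. Hence $H^{k}$ contains a copy of $\cO$.

Suppose that $H_{2k}(X;\Q)$ is generated by $b$ elements, and fix an integer $d>2b$. The space $P^{k}$ lies in a finite dimensional $t$-invariant subspace of $H^{k}$. Choose $c\in\Q\setminus\{0\}$ which is not an eigenvalue of $t^{d}$ on this subspace, and set
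\[
W=\{v\in\cO: t^{d}v=cv\}\subset H^{k}.
\]
Then $\dim W=d$ and $W\cap P^{k}=0$.

The product of two elements of $W$ lies in the kernel of $t^{d}-c^{2}$ on $H^{2k}$. This kernel is dual to the quotient of $H_{2k}(X;\Q)$ by a polynomial of degree $d$, so its dimension is at most $db$. Since $\dim\mathrm{Sym}^{2}W=d(d+1)/2>db$, there is a non-zero quadratic form $f$ in a basis $x_{1},\dots,x_{d}$ of $W$ which vanishes in $H^{2k}$.

Let $B=\Q[x_{1},\dots,x_{d}]\otimes\Lambda(y)$ with $dy=f$. Define $\varphi$ by choosing locally finite representatives of the $x_{i}$, and a locally finite primitive of the resulting representative of $f$. By \eqref{eq:spherical}, $W$ injects into $\Hom(\pi_{k}(X),\Q)$, so $\pi_{k}(X)\otimes\Q\to\pi_{k}\real{B}$ is onto. The only other homotopy group of $\real{B}$ is $\pi_{2k-1}\real{B}=\Q$. The quadratic part of the differential is dual to the Whitehead product \cite[Proposition 13.16]{FHT01}, and $f\ne 0$. So this group is spanned by a Whitehead product of two elements of $\pi_{k}\real{B}$, and it also lies in the image. Proposition \ref{prop:hurewicz} follows. \qed

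\subsection{Reduction modulo a prime and classes in the free loop space}
\label{sec:modp}

\subsubsection{The classes detected by a test algebra}

Let $S$ be a field or a ring $\Z[1/D]$, and let $B$ be a test algebra over $S$. Cochains with values in $S$ do not commute, so we replace $B$ by its cobar--bar resolution
\[
\widehat B=\Cobar(\Barc(B))\longrightarrow B.
\]
This map is a quasi-isomorphism, and its formation commutes with change of the ring $S$. The dga $\widehat B$ is the tensor algebra on a free $S$-module concentrated in degrees $\ge 2$, of finite rank in each degree. It is cofibrant: a quasi-isomorphism of dgas induces a bijection on homotopy classes of dga maps out of $\widehat B$; see \cite[\S3]{FHT95}. In particular, the set of homotopy classes of maps $\widehat B\to C^{*}(Y;S)$ is the same for simplicial and for singular cochains.

Write $\cE(B)=\Ext_{B}(S,S)$, graded homologically. The following is proved in Appendix \ref{sec:appendix}.

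\begin{prop}\label{prop:detect}
The algebra $\cE(B)$ is a free $S$-module of finite rank in each degree. It contains elements $\omega$ and $u$, of degrees $q_{0}=\sum(|x_{i}|-1)$ and $q_{1}=|y|-1$, and the triple $(\cE(B),\omega,u)$ is compatible with change of rings. If $Y$ is a path-connected pointed space, a dga map $\psi:\widehat B\to C^{*}(Y;S)$ induces an algebra homomorphism
\[
\theta_{\psi}:H_{*}(\Om Y;S)\to\cE(B),
\]
depending only on the homotopy class of $\psi$, with the following properties.
\begin{enumerate}
\item It is natural in $Y$ and $S$, and it sends the class of each point of $\Om Y$ to $1$.
\item It is an isomorphism if $S=\Q$, $Y$ is simply connected, and $\psi$ is a quasi-isomorphism.
\item If $S$ is a field and $\theta_{\psi}(h)=\omega u^{j}$ for some $j\ge 0$, then $h$ has non-zero image in $H_{*}(LY;S)$.
\end{enumerate}
\end{prop}

\subsubsection{Descent to a finite cover}

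Let $\varphi:B\to A^{*}(X)_{\fin}$ be given by Proposition \ref{prop:hurewicz}. By Lemma \ref{lem:derham} and cofibrancy, there is a dga map
\[
\psi:\widehat B\to C^{*}(X;\Q)_{\fin}
\]
which, after composition into $D^{*}(X)_{\fin}$, is homotopic to $\widehat B\to B\to A^{*}(X)_{\fin}\to D^{*}(X)_{\fin}$.

We claim that $\theta_{\psi}:H_{*}(\Om X;\Q)\to\cE(B)$ is surjective. Since \eqref{eq:zigzag} is natural, $\psi$ is homotopic, as a map to $C^{*}(X;\Q)$, to the pullback of a quasi-isomorphism $\widehat B\to C^{*}(\real{B};\Q)$. By Proposition \ref{prop:detect}(i) and (ii), $\theta_{\psi}$ is therefore identified with the map $H_{*}(\Om X;\Q)\to H_{*}(\Om\real{B};\Q)$. By the Milnor--Moore theorem \cite[Theorem 21.5]{FHT01}, the target is generated as an algebra by spherical classes. These lie in the image by Proposition \ref{prop:hurewicz}, which proves the claim. Choose homogeneous classes $w,z\in H_{*}(\Om X;\Q)$ with
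\begin{equation}\label{eq:wz}
\theta_{\psi}(w)=\omega,\qquad\theta_{\psi}(z)=u.
\end{equation}

The simplicial cochains of $X$ vanish above degree $n$. Thus $\psi$ is determined by its values on the finitely many generators $v$ of $\widehat B$ of degree at most $n$. Each cochain $\psi(v)$ is locally finite. It is therefore determined by finitely many elements of $\cO$, namely the functions
\[
g\mapsto\psi(v)(g\sigma),
\]
where $\sigma$ runs over one lift of each simplex of $M$.

Choose $D$ so that Lemma \ref{lem:fin}(iii) applies to all these functions, and so that $f$ has coefficients in $\Z[1/D]$. Then $B$ and $\psi$ are defined over $\Z[1/D]$. Replacing $D$ by a multiple, we may also lift $w$ and $z$ to $H_{*}(\Om X;\Z[1/D])$. The identities \eqref{eq:wz} then hold over $\Z[1/D]$, because $\cE(B)$ is torsion free.

Let $p\nmid D$ be a prime, and reduce $B$, $\psi$, $w$ and $z$ modulo $p$. By Lemma \ref{lem:fin}(iii), there is a finite index subgroup $\pi'\subset\pi$ which fixes the reductions of all the $\psi(v)$. Put $M'=X/\pi'$. The $\pi'$-invariant cochains of $X$ are the cochains of $M'$, so the reduction of $\psi$ is the pullback of a dga map
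\[
\psi':\widehat B\otimes\F_{p}\to C^{*}(M';\F_{p}).
\]
Let $w',z'\in H_{*}(\Om M';\F_{p})$ be the images of $w$ and $z$. They are supported in the component of contractible loops, and by naturality $\theta_{\psi'}(w')=\omega$ and $\theta_{\psi'}(z')=u$.

\subsubsection{Proof of Theorem \ref{thm:loops}}

For $g\in\pi'$, let $[g]\in H_{0}(\Om M';\F_{p})$ be the class of a loop representing $g$. Consider the Pontryagin product
\[
h_{g,j}=w'\cdot(z')^{j}\cdot[g]\in H_{q_{0}+jq_{1}}(\Om M';\F_{p}).
\]
We have $\theta_{\psi'}(h_{g,j})=\omega u^{j}$. By Proposition \ref{prop:detect}(iii), the image of $h_{g,j}$ in $H_{*}(L_{g}M';\F_{p})$ is non-zero.

Represent $w'$ and $z'$ by cycles of smooth based loops, and represent a finite symmetric generating set of $\pi'$ by smooth based loops. By compactness, all these loops have speed at most some constant $C$. The class $h_{g,j}$ is a product of $1+j+|g|$ such factors. If we concatenate them, allotting equal time to each factor, we obtain a representative consisting of loops of speed at most $C(1+j+|g|)$. This proves the theorem. \qed

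\subsection{Floer homology and closed Reeb orbits}
\label{sec:floer}

\subsubsection{The mean index}

The tangent spaces to the fibers of $S^{*}M$ form a Lagrangian subbundle of the contact distribution. This determines, up to homotopy, a trivialization of the square of its complex determinant, and hence a mean index $\widehat\mu(\gamma)\in\R$ for every closed Reeb orbit. If $M$ is oriented, it also determines the Conley--Zehnder index $\CZ(\gamma)$ of a non-degenerate orbit; for a closed geodesic this is the Morse index.

We use the following standard properties; see \cite[\S3]{SZ92}. The mean index satisfies $\widehat\mu(\gamma^{k})=k\widehat\mu(\gamma)$, and it is unchanged by lifting a closed orbit to a cover of $M$. It is continuous under smooth convergence of contact forms and closed orbits. For a non-degenerate orbit, $|\widehat\mu(\gamma)-\CZ(\gamma)|\le n-1$.

\subsubsection{The Viterbo isomorphism}

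Let $M$ be a closed oriented Riemannian manifold, $\F$ a field, and $g$ a non-trivial free homotopy class. A contact form $\alpha$ can be written as $\lambda/r_{\alpha}$, where $\lambda$ is the Liouville form and $r_{\alpha}$ is a positive $1$-homogeneous function on the complement of the zero section in $T^{*}M$. Let $\alpha_{0}$ be the form for which $r_{\alpha_{0}}$ is the Riemannian norm.

Suppose that $a>0$ is not the period of a closed Reeb orbit of $\alpha$; this excludes a set of measure zero. Let $\HF^{a}_{*}(\alpha;g)$ be the Floer homology over $\F$, in the class $g$, of a Hamiltonian which equals $ar_{\alpha}$ up to a constant outside a compact set. We twist the signs in the differential by the transgression of $w_{2}(M)$, as in \cite{AS14,Abo15}. We need three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item If $ar_{\alpha}\le br_{\beta}$, there is a continuation map $\HF^{a}_{*}(\alpha;g)\to\HF^{b}_{*}(\beta;g)$. These maps are compatible with composition, and their colimit is the symplectic homology $\SH_{*}(T^{*}M;g)$; see \cite{Vit99,MU19}.
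\item There are isomorphisms $\HF^{a}_{*}(\alpha_{0};g)\cong H_{*}(L^{\le a}_{g}M;\F)$, compatible with increasing $a$. In particular, $\SH_{*}(T^{*}M;g)\cong H_{*}(L_{g}M;\F)$. See \cite{Vit99,SW06,AS06,AS14,Abo15}, and \cite{Web06,CHO23} for the filtered statement.
\item If $\alpha$ is non-degenerate, then $\HF^{a}_{*}(\alpha;g)$ is the homology of a complex with two generators, of degrees $\CZ(\gamma)$ and $\CZ(\gamma)+1$, for each closed Reeb orbit $\gamma$ in the class $g$ of period less than $a$; see \cite{CFHW96}.
\end{enumerate}

\begin{prop}\label{prop:carrier}
For every contact form $\alpha$ on $S^{*}M$ there is a constant $\kappa$ with the following property. If $g$ is non-trivial and $H_{q}(L^{\le a}_{g}M;\F)\to H_{q}(L_{g}M;\F)$ is non-zero, then $\alpha$ has a closed Reeb orbit $\gamma$ in the class $g$, of period at most $\kappa(a+2)$, with $|\widehat\mu(\gamma)-q|\le n$.
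\end{prop}

\begin{proof}
Choose non-degenerate contact forms $\alpha_{i}$, $i\ge 1$, converging smoothly to $\alpha$, and choose $\kappa$ with $r_{\alpha_{0}}\le\kappa r_{\alpha_{i}}$ for all $i$. Pick $a'\in(a,a+1)$ which is not a period of $\alpha_{0}$, and $b_{i}\in(\kappa(a+1),\kappa(a+2))$ which is not a period of $\alpha_{i}$.

By (F2), the map $\HF^{a'}_{q}(\alpha_{0};g)\to\SH_{q}(T^{*}M;g)$ is non-zero. By (F1), it factors through $\HF^{b_{i}}_{q}(\alpha_{i};g)$, so this group is non-zero. By (F3), $\alpha_{i}$ has a closed orbit $\gamma_{i}$ in the class $g$, of period less than $\kappa(a+2)$, with $\CZ(\gamma_{i})\in\{q-1,q\}$. Thus $|\widehat\mu(\gamma_{i})-q|\le n$.

The periods of the $\gamma_{i}$ are bounded away from zero, since $g$ is non-trivial. By the Arzel\`a--Ascoli theorem, a subsequence converges to a closed Reeb orbit of $\alpha$ in the class $g$. The bounds on the period and the mean index pass to the limit.
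\end{proof}

\subsection{Counting the orbits}
\label{sec:count}

Call $([\gamma],\widehat\mu(\gamma))$ the \emph{type} of a closed orbit $\gamma$. Recall that $P_{\alpha}(T)$ counts the types of simple closed orbits of period at most $T$. Let $Q_{\alpha}(T)$ count the types of all closed orbits of period at most $T$. We may assume that $P_{\alpha}(T)$ is finite for every $T$, as otherwise there is nothing to prove.

The type of $\gamma^{k}$ is determined by $k$ and the type of $\gamma$. Hence
\begin{equation}\label{eq:iterates}
Q_{\alpha}(T)\le\sum_{k\ge 1}P_{\alpha}(T/k).
\end{equation}
Periods are bounded away from zero, so this sum has $O(T)$ non-zero terms.

\subsubsection{Finite covers}
\label{sec:covers}

Let $M'\to M$ be a cover of degree $d$, and let $\alpha'$ be the pullback of $\alpha$. A simple closed orbit of $\alpha'$ projects to $\gamma^{k}$, where $\gamma$ is simple and $k\le d$. At most $d$ free homotopy classes of $M'$ lie over a given class of $M$. It follows that $P_{\alpha'}(T)\le d^{2}P_{\alpha}(T)$, and similarly $N_{\alpha'}(T)\le dN_{\alpha}(T)$. We may therefore replace $M$ by a finite cover at any point. In particular, we assume that $M$ is oriented.

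Suppose now that $M$ satisfies the hypotheses of Theorem \ref{thm:loops}, and replace $M$ by the cover $M'$ provided there. Combining that theorem with Proposition \ref{prop:carrier}, we find a constant $C_{1}$ with the following property. For every non-trivial $g\in\pi_{1}(M)$ and every $j\ge 0$ there is a closed orbit in the class $g$, of period at most $C_{1}(|g|+j)$, whose mean index is within $n$ of $q_{0}+jq_{1}$. A given real number is within $n$ of at most $2n+1$ of the integers $q_{0}+jq_{1}$. Letting $j$ range over $0,\dots,J$, we obtain:
\begin{equation}\label{eq:many}
\parbox{0.85\textwidth}{if $1\le|g|\le J$, the closed orbits in the class $g$ of period at most $2C_{1}J$ have at least $J/(2n+1)$ distinct types.}
\end{equation}

\subsubsection{Proof of Theorem \ref{thm:main} for virtually cyclic groups}
\label{sec:cyclic}

Passing to a finite cover, assume that $M$ is oriented and $\pi_{1}(M)=\Z$. If the universal cover were rationally acyclic, $M$ would have the rational homology of a circle. This is impossible, since $n\ge 2$ and $H_{n}(M;\Q)\ne 0$. So we may assume that \eqref{eq:many} holds.

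Let $m$ be a prime number, and apply \eqref{eq:many} with $g=J=m$. Consider an orbit in the class $m$, of period at most $2C_{1}m$, which is not simple. Its multiplicity divides $m$, so it is the $m$-th iterate of a simple orbit of period at most $2C_{1}$. Such iterates account for at most $P_{\alpha}(2C_{1})$ types. Summing over the primes $m\le J$ gives
\[
P_{\alpha}(2C_{1}J)\ \ge\sum_{m\le J,\ m\text{ prime}}\Big(\frac{m}{2n+1}-P_{\alpha}(2C_{1})\Big).
\]
By the prime number theorem, the right hand side is asymptotic to $J^{2}/((4n+2)\log J)$. This proves the first inequality.

Next, apply \eqref{eq:many} to all the classes $g=1,\dots,J$. This gives $Q_{\alpha}(2C_{1}J)\ge J^{2}/(2n+1)$. Suppose that $P_{\alpha}(T)/T^{2}\to 0$. This ratio is then bounded on $(0,\infty)$, so \eqref{eq:iterates} and dominated convergence give
\[
\frac{Q_{\alpha}(T)}{T^{2}}\le\sum_{k\ge 1}\frac{1}{k^{2}}\cdot\frac{P_{\alpha}(T/k)}{(T/k)^{2}}\longrightarrow 0.
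\]
This is a contradiction, and the second inequality follows.

\subsubsection{Proof of Theorem \ref{thm:main} for the remaining groups}
\label{sec:other}

Applying Proposition \ref{prop:carrier} with $q=0$ gives a constant $C_{2}$ such that the conjugacy class of every non-trivial $g\in\pi_{1}(M)$ contains a closed orbit of period at most $C_{2}|g|$.

Suppose that $\pi_{1}(M)$ is virtually nilpotent but not virtually cyclic. Then a finite index subgroup surjects onto $\Z^{2}$, and we pass to the corresponding cover. Each vector $v\in\Z^{2}$ lifts to an element of word length $O(|v|)$. If $v$ is primitive, an orbit in the class of this lift is simple. The primitive vectors have positive density, so $P_{\alpha}(T)\ge cT^{2}$ for some $c>0$ and all large $T$.

Suppose that $\pi_{1}(M)$ is not virtually nilpotent. After passing to a finite cover, it is either solvable, or linear and not virtually solvable. In both cases the number of conjugacy classes meeting the ball of radius $J$ is at least $e^{cJ}$, for some $c>0$ and all large $J$. This is proved in \cite{BC10} in the first case and in \cite{BCLM13} in the second. Thus $Q_{\alpha}$ grows exponentially, and by \eqref{eq:iterates} so does $P_{\alpha}$. This completes the proof of Theorem \ref{thm:main}. \qed

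\subsubsection{Proof of Theorem \ref{thm:rank}}

Passing to a finite cover, assume that $\pi_{1}(M)=\Z^{r}$ and that \eqref{eq:many} holds. Since $r\ge 2$, there are at least $cJ^{r}$ primitive classes $g$ with $|g|\le J$, for some $c>0$. Every orbit in a primitive class is simple. Therefore $P_{\alpha}(2C_{1}J)\ge cJ^{r+1}/(2n+1)$. \qed

\subsubsection{Proof of Theorem \ref{thm:resfin}}

We may assume that $M$ is oriented. Suppose that there are only finitely many simple closed orbits. As in \S\ref{sec:other}, every non-trivial conjugacy class contains a closed orbit. So $\pi_{1}(M)$ is the union of the conjugates of finitely many cyclic subgroups. By \cite{BCEL}, an infinite residually finite group with this property is infinite cyclic or infinite dihedral. This contradicts \S\ref{sec:cyclic}. \qed

\appendix

\section{Test algebras and the homology of loop spaces}
\label{sec:appendix}

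We prove Proposition \ref{prop:detect}. The ingredients are standard. We spell out how they fit together because $Y$ is not assumed to be simply connected.

\subsection{From cochains to loop spaces}
\label{sec:twisting}

The normalized bar construction $\Barc(B)$ is free of finite rank in each degree, since $B^{0}=S$ and $B^{1}=0$. Its graded dual
\[
U=\Barc(B)^{\vee}=\Cobar(B^{\vee})
\]
is a dga with $U_{0}=S$ and $H_{*}(U)=\cE(B)$.

Let $C_{*}(Y)$ be the coalgebra of normalized chains on the singular simplices of $Y$ whose vertices lie at the base point. A dga map $\psi:\widehat B\to C^{*}(Y)$ is the same as a twisting cochain $\Barc(B)\to C^{*}(Y)$. By transposition this is the same as a twisting cochain $C_{*}(Y)\to U$, and hence as a dga map
\[
\Psi:\Cobar(C_{*}(Y))\to U.
\]
Homotopic maps $\psi$ give homotopic maps $\Psi$. We use two results, both valid for every path-connected space $Y$.
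\begin{enumerate}[label=(\alph*)]
\item The dga $\Cobar(C_{*}(Y))$ is naturally quasi-isomorphic to the dga $C_{*}(\Om Y)$ of chains on Moore loops. This is due to Adams \cite{Ada56} for simply connected $Y$, and to Rivera and Zeinalian \cite{RZ18} in general.
\item There is an isomorphism $\HH_{*}(C_{*}(\Om Y))\cong H_{*}(LY)$, under which the inclusion of the Hochschild chains of length zero corresponds to the inclusion $\Om Y\to LY$; see \cite[\S V]{Goo85}.
\end{enumerate}
Define $\theta_{\psi}=H_{*}(\Psi)$, using (a). By (b) and the functoriality of Hochschild homology, we have a commutative square
\begin{equation}\label{eq:square}
\begin{tikzcd}
H_{*}(\Om Y;S)\arrow[r,"\theta_{\psi}"]\arrow[d] & H_{*}(U)\arrow[d,"\iota"]\\
H_{*}(LY;S)\arrow[r] & \HH_{*}(U).
\end{tikzcd}
\end{equation}

The construction is natural in $Y$ and $S$. In degree zero $\theta_{\psi}$ is the augmentation, because $\Psi$ preserves augmentations and $U_{0}=S$. This proves (i). Under the hypotheses of (ii), the transpose of $\theta_{\psi}$ is the composition
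\[
\Tor^{B}(\Q,\Q)\cong\Tor^{\widehat B}(\Q,\Q)\to\Tor^{C^{*}(Y)}(\Q,\Q)\to H^{*}(\Om Y;\Q).
\]
The first arrow is bijective because $\psi$ is a quasi-isomorphism. The second is the Eilenberg--Moore isomorphism for a simply connected space with rational homology of finite type. This proves (ii).

\subsection{The Hochschild homology of a test algebra}
\label{sec:tate}

We resolve $B$ as a module over $B\otimes B$ by Tate's method \cite{Tat57}. Denote the generators of the two factors by $x_{i}',y'$ and $x_{i}'',y''$. Choose homogeneous polynomials $f_{i}$ with
\[
f(x')-f(x'')=\sum_{i}f_{i}(x',x'')\,(x_{i}'-x_{i}'').
\]
The $f_{i}$ have no constant term, because $f$ has no linear term. Put
\[
R=B\otimes B\otimes\Lambda(\bar x_{1},\dots,\bar x_{s})\otimes\Gamma(\bar y),
\]
where $|\bar x_{i}|=|x_{i}|-1$, $|\bar y|=|y|-1$, and $\Gamma(\bar y)$ is the divided power algebra with basis $\gamma_{j}(\bar y)$, $j\ge 0$. The differential is given by
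\[
d\bar x_{i}=\delta_{i}:=x_{i}'-x_{i}'',\qquad d\gamma_{j}(\bar y)=\epsilon\,\gamma_{j-1}(\bar y),\qquad\epsilon:=y'-y''-\sum_{i}f_{i}\bar x_{i}.
\]
It squares to zero, since $d\epsilon=0$ and $\epsilon^{2}=0$. Using $\delta_{i}$ and $\epsilon$ as generators in place of $x_{i}'$ and $y'$, we see that $R$ is the tensor product of $B$ with the complexes $S[\delta_{i}]\otimes\Lambda(\bar x_{i})$ and $\Lambda(\epsilon)\otimes\Gamma(\bar y)$. Each of these has homology $S$. Hence $R\to B$ is a semifree resolution.

It follows that $\HH_{*}(B)$ is the homology of $B\otimes\Lambda(\bar x_{1},\dots,\bar x_{s})\otimes\Gamma(\bar y)$, with
\[
d\bar x_{i}=0,\qquad d\gamma_{j}(\bar y)=-\sum_{i}f_{i}(x,x)\,\bar x_{i}\,\gamma_{j-1}(\bar y).
\]
Applying the augmentation $B\to S$ kills the differential, so
\[
\Tor^{B}(S,S)=\Lambda(\bar x_{1},\dots,\bar x_{s})\otimes\Gamma(\bar y),
\]
and $\cE(B)$ is the graded dual of this free module. Consider the elements
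\[
e_{j}=\bar x_{1}\cdots\bar x_{s}\,\gamma_{j}(\bar y),\qquad j\ge 0.
\]
They are cycles in the complex computing $\HH_{*}(B)$, because every term of $de_{j}$ contains the square of some $\bar x_{i}$. Thus
\begin{equation}\label{eq:lift}
e_{j}\text{ lies in the image of }\HH_{*}(B)\to\Tor^{B}(S,S).
\end{equation}

Let $\omega\in\cE(B)$ be the functional which is $1$ on $e_{0}$ and $0$ on the other basis monomials. The operator $\gamma_{j}(\bar y)\mapsto\gamma_{j-1}(\bar y)$, extended linearly over the other tensor factors, is a chain endomorphism of $R$. It defines a class in the Hochschild cohomology of $B$. Let $u\in\cE(B)$ be the image of this class; it is central, as is every element coming from Hochschild cohomology. Multiplication by $u$ is precomposition with the operator above, so
\begin{equation}\label{eq:pairing}
\langle\omega u^{j},e_{j}\rangle=1.
\end{equation}
All these constructions commute with change of rings.

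It remains to prove (iii), so let $S$ be a field. The dga $U=\Cobar(B^{\vee})$ is a tensor algebra. Its Hochschild homology is therefore computed by the coHochschild complex $B^{\vee}\otimes U$, and $\iota$ is induced by the inclusion of the subcomplex $1\otimes U$; see \cite{JM92,HPS09}. This inclusion is the graded dual of the projection $B\otimes\Barc(B)\to\Barc(B)$ from the normalized Hochschild complex of $B$. In other words, $\iota$ is the transpose of $\HH_{*}(B)\to\Tor^{B}(S,S)$. By \eqref{eq:lift} and \eqref{eq:pairing}, we have $\iota(\omega u^{j})\ne 0$. Statement (iii) now follows from the square \eqref{eq:square}. \qed

\end{document}
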